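\documentclass{amsart}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\fol}{\text{\rm F{\o}l}}
\newcommand{\av}{\operatorname*{av}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sS}{\mathsf S}
\newcommand{\sP}{\mathsf P}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title[F{\o}lner functions of Grigorchuk groups]{Isoperimetric inequalities for
product subgroups and the F{\o}lner functions of Grigorchuk groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

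\begin{document}

\begin{abstract}
We prove an isoperimetric inequality for groups containing a direct power $N^m$.
It gains a factor $\sqrt m$ over estimates based on word length, and it can be
iterated. We use it to determine, up to the usual equivalence, the F{\o}lner
function and the return probability of every Grigorchuk group of intermediate
growth. Erschler and Zheng showed that these F{\o}lner functions are at least
exponential. We find that none of them is exponential. The first Grigorchuk group
has F{\o}lner function $\exp(n^2)$ and return probability $\exp(-\sqrt n)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be an amenable group with a finite symmetric generating set $S$. For a
finite set $V\subset G$ put $\partial_SV=\{v\in V: vS\not\subset V\}$. The
F{\o}lner function $\fol_{G,S}(n)$, $n>0$, is the least cardinality of a non-empty
set $V$ with $\#\partial_SV\le\#V/n$. We write $f_1\preceq f_2$ if
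$f_1(n)\le Cf_2(Cn)$ for some constant $C$, and $\simeq$ for the associated
equivalence.

Erschler and Zheng \cite[Theorem 1.1]{EZ} proved the following extension of the
inequality of Coulhon and Saloff-Coste \cite{CSC}. If $T=T^{-1}$ lies in the ball
of radius $r$ and $\#\partial_SV\le\#V/(24r)$, then $V$ has a non-empty subset $V'$
with $\#(vT\cap V')\ge\#T/4$ for all $v\in V'$. Choosing $T$ in a product of
subgroups, they deduced that Grigorchuk groups have at least exponential F{\o}lner
functions. Better constants do not lead further (Remark \ref{rem:half}). The loss
comes from charging every element of $T$ its full word length. In the inequality
below, the factors of the product share the cost of a single closed path.

We let a group act on functions by $(gf)(x)=f(xg)$, and write $\av$ for the average
over a finite index set. A \emph{necklace} of length $k$ in a group $N$ is a
sequence $(F_l)_{l\in\Z/k}$ of finite subgroups. A \emph{loop} for this necklace is
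a sequence $(f_l)_{l\in\Z/k}$ of functions on $N$ in which $f_l$ is
$F_l$-invariant. Suppose that $\iota_1,\dots,\iota_m\colon N\to G$ are embeddings
whose images generate their direct product. The necklace of length $km$ in $G$
given by
\[
\tilde F_{i+lm}=\iota_i(F_l),\qquad 1\le i\le m,\quad l\in\Z/k,
\]
is called an \emph{$m$-fold interlacing} of $(F_l)$.

For $M>0$ and finitely supported $p,q\ge0$ put
\[
\cD_M(p,q)=\max_{\|z\|_\infty\le M}
\Big\{2\ip{q-p}{z}-\big\langle\tfrac{p+q}2,z^2\big\rangle\Big\}.
\]
This quantity is quadratic in $q-p$ where $q/p$ is within about $M$ of $1$, and
linear elsewhere. For $d>1$ let $\|\cdot\|_{(d)}$ be the norm of $\ell^{d/(d-1)}$.
The uniform probability measure on $V$ has norm $(\#V)^{-1/d}$. We say that a
necklace satisfies the Sobolev inequality $\sS(d,M,R,\delta)$ if
\[
\av_l\|p_l\|_{(d)}\le R\,\av_l\cD_M(p_l,p_{l+1})+\delta
\]
for every loop $(p_l)$ of finitely supported probability measures.

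\begin{thm}\label{thm:main}
For each $k\ge2$ there is a constant $C$ with the following property. If a necklace
of length $k$ satisfies $\sS(d,\,0.9\,mM,\,R,\,\delta)$, then every $m$-fold
interlacing of it satisfies
\[
\sS\big(md,\ M,\ mR+CM^{-2},\ \delta+C\sqrt{mM}\big).
\]
\end{thm}

The coefficient of $mR$ is exactly $1$, which allows us to apply the theorem an
unbounded number of times. A single application gives the following.

\begin{cor}\label{cor:tour}
Let $N$ be an infinite group generated by a set $T=\{t_l:l\in\Z/k\}$ of
involutions, and let $\iota_1,\dots,\iota_m\colon N\to G$ be as above. Suppose that
there are $g_j\in G$, $j\in\Z/km$, such that $g_j^{-1}g_{j+1}$ and
$g_j^{-1}\iota_i(t_l)g_j$ have $S$-length at most $b$ whenever $j=i+lm$. Then, with
$C$ depending only on $k$,
\[
\fol_{G,S}(Cbn\sqrt m)\ge\fol_{N,T}(n)^{m/C}\qquad\text{for all }n\ge C\sqrt m .
\]
\end{cor}

Here the elements $\iota_i(t_l)$ are, up to a common conjugation, only known to
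have length $O(bm)$. An estimate through their lengths would have $m$ in place of
$\sqrt m$ on the left.

Our main application is to the groups $G_\omega$ of intermediate growth constructed
by Grigorchuk \cite{Gri}. They are indexed by the sequences
$\omega=\omega_1\omega_2\dots$ in three letters that are not eventually constant,
and $\omega=012012\dots$ gives the first Grigorchuk group. We use the standard
generating set $S$. To our knowledge, the bound
$\fol_{G_\omega}(n)\succeq\exp(n)$ of \cite[Example 1.3]{EZ} has not been improved,
even for the first Grigorchuk group; it is the bound used in \cite{Gou}.

Cut the word $\omega_1\dots\omega_j$ into maximal constant blocks, of lengths
$L_1,\dots,L_\nu$, and put
\[
R_\omega(j)=\sum_{i=1}^{\nu}2^{L_1+\dots+L_{i-1}}\,4^{L_i}.
\]

\begin{thm}\label{thm:grig}
There are absolute constants $c,C>0$ such that for every $\omega$ that is not
eventually constant and every $j\ge1$,
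\[
\fol_{G_\omega,S}\big(C\sqrt{R_\omega(j)}\big)\ge\exp(c2^j),\qquad
\fol_{G_\omega,S}\big(c\sqrt{R_\omega(j)}\big)\le\exp(C2^j).
\]
Consequently $\fol_{G_\omega}(n)\simeq\exp(2^{J(n)})$, where
$J(n)=\min\{j\ge1:R_\omega(j)\ge n^2\}$. In particular, the F{\o}lner function of
the first Grigorchuk group is equivalent to $\exp(n^2)$.
\end{thm}

Grigorchuk's conjecture that the F{\o}lner function of an arbitrary group is
polynomial or at least exponential (see \cite[Section 1]{EZ}) is not settled here.

\subsection{Oscillation of F{\o}lner functions and return probabilities}

Long constant blocks in $\omega$ make the F{\o}lner function nearly exponential on
some scales \cite[Section 1.1]{EZ}. Theorem \ref{thm:grig} shows that this cannot
happen on all scales.

\begin{cor}\label{cor:osc}
Let $\omega$ be not eventually constant.
\begin{enumerate}
\item[(i)] We have $\fol_{G_\omega}(n)\preceq\exp(n^2)$, with equivalence if and
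only if the constant blocks of $\omega$ have bounded length.
\item[(ii)] We have $\fol_{G_\omega,S}(n)\ge\exp(cn^{3/2})$ for arbitrarily large
$n$. For some $\omega$ the exponent $3/2$ cannot be increased.
\end{enumerate}
\end{cor}

\begin{cor}\label{cor:return}
Let $\mu$ be a symmetric probability measure on $G_\omega$ with finite generating
support, and let $I(n)=\min\{j\ge1:2^jR_\omega(j)\ge n\}$. For large $n$, the
quantity $-\log\mu^{(2n)}(e)$ lies between two positive constant multiples of
$2^{I(n)}$. On the first Grigorchuk group it is of order $\sqrt n$.
\end{cor}

\subsection{Relation to earlier methods}

Lower bounds obtained from product subgroups go back to Erschler's work on wreath
products \cite{Ers} and to Gromov \cite{Gro}. Renormalization on self-similar groups
was used by Bartholdi and Vir\'ag \cite{BV} and by Kaimanovich \cite{Kai} in the
direction opposite to ours, to bound entropy from above. On the first Grigorchuk
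group it gives entropy $O(\sqrt n)$ for a suitable measure \cite{BE}, so the lower
bound $\exp(-C\sqrt n)$ on the return probability was known. Tensor products of
slowly varying vectors serve as almost invariant vectors in \cite{JNS,SCZ}, and we
do not claim the bound $\fol\preceq\exp(n^2)$ as new. Our contributions are the
lower bounds on F{\o}lner functions, and a second order correction to the tensor
construction which makes the upper bound match them for every $\omega$. The stopping
rule in Section \ref{sec:ineq} is in the spirit of Gundy's decomposition of
martingales \cite{Gun}.

\section{Proofs of the inequalities for product subgroups}\label{sec:ineq}

In this section $C$ denotes constants that depend only on $k$.

The maximum defining $\cD_M$ can be taken point by point. Thus $\cD_M$ is
symmetric, homogeneous of degree one, additive over disjoint supports and
non-decreasing in $M$. For probability measures we have
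\begin{gather}
2M\|p-q\|_1-M^2\le\cD_M(p,q)\le2M\|p-q\|_1,\label{eq:l1}\\
\cD_M(p,q)\ge M\|\sqrt p-\sqrt q\|_2^2\qquad(M\le1).\label{eq:l2}
\end{gather}
For the lower bounds take $z=M\operatorname{sign}(q-p)$ and $z=M(q-p)/(q+p)$
respectively. We also use that $\|f\|_{(d)}\le\|f\|_1$, and that
$\|f\|_{(d)}\le\|f\|_\infty^{1/d}$ if $\|f\|_1\le1$.

Fix an interlacing and a set $X_0\ni e$ of representatives for the left cosets of
$\prod\iota_i(N)$. Writing $x=x_0\iota_1(x_1)\cdots\iota_m(x_m)$ identifies $G$
with $X_0\times N^m$. Right multiplication by $\iota_i(N)$ changes only $x_i$. For
$1\le i\le m+1$ let $Y_i$ be the partition of $G$ into the \emph{cylinders}
obtained by fixing $x_0,\dots,x_{i-1}$. If $\mu$ is a measure, $i\le m$, and
$y\in Y_i$ has $\mu(y)>0$, then $\mu^y$ denotes the conditional law of $x_i$ given
$y$.

\begin{lem}\label{lem:tensor}
For every finitely supported $\mu\ge0$ on $G$,
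\[
\|\mu\|_{(md)}\le\frac1m\sum_{i=1}^m\sum_{y\in Y_i}\mu(y)\|\mu^y\|_{(d)}.
\]
\end{lem}

\begin{proof}
By duality, $\|f\|_{(d)}$ is the supremum of $\ip{f}{\pi^{1/d}}$ over probability
measures $\pi$ when $f\ge0$. Let $\pi$ be a probability measure on $G$, and let
$y_i\in Y_i$ be the cylinder containing $x$. If $\pi(x)>0$, then
\[
\pi(x)^{1/md}\le\prod_i\pi^{y_i}(x_i)^{1/md}\le\frac1m\sum_i\pi^{y_i}(x_i)^{1/d}.
\]
Integrate this against $\mu$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $(p_j)_{j\in\Z/km}$ be a loop of finitely supported probability measures for
the interlacing. Put
\[
K=mM,\qquad\kappa=\sqrt K,\qquad E=m^2\av_j\cD_M(p_j,p_{j+1}),
\]
and define two functions on $G$ by $\mu=\max_jp_j$ and $U=\sum_j|p_{j+1}-p_j|$.
Then $0\le\mu-p_j\le U$. We must show that
\begin{equation}\label{eq:goal}
\av_j\|p_j\|_{(md)}\le RE/m+CE/K^2+\delta+C\kappa .
\end{equation}
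The left side is at most $1$. So we may assume that $\delta\le1$, $E\le K^2$,
$RE\le m$, and that $\kappa$ is smaller than a constant depending on $k$. We ignore
points and cylinders of $\mu$-measure zero, and write $\|Z\|_\mu^2=\ip{\mu}{Z^2}$.

If $|Z_j|\le K$ for all $j$, then testing $\cD_M(p_j,p_{j+1})$ with
$\operatorname{sign}(p_{j+1}-p_j)|Z_j|/m$ gives
\begin{equation}\label{eq:test}
2\sum_j\ip{|p_{j+1}-p_j|}{|Z_j|}\le kE+\frac1m\sum_j\|Z_j\|_\mu^2 .
\end{equation}
In particular,
\begin{equation}\label{eq:testU}
2\ip{U}{|Z|}\le k(E+\|Z\|_\mu^2)\qquad\text{if }|Z|\le K.
\end{equation}
We shall assemble the $Z_j$ from optimal test functions for the conditional laws.

\medskip\noindent\emph{Step 1: steady cylinders.}
Take $Z=K$ in \eqref{eq:testU}. Since $\mu(G)\le1+\|U\|_1$, we get
$\|U\|_1\le2kK$, and so $\mu(G)\le1+CK$.

Call a cylinder $y$ \emph{steady} if $U(y)\le\kappa\mu(y)$. In that case, for all
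$j$,
\begin{equation}\label{eq:steady}
(1-\kappa)\mu(y)\le p_j(y)\le\mu(y),
\end{equation}
and $\|\mu^y-p_j^y\|_1\le2\kappa$ when $y\in Y_i$, $i\le m$. Let $\Omega$ be the
union of the cylinders that are not steady. It is the disjoint union of the maximal
ones, so $\kappa\mu(\Omega)\le U(\Omega)$. With $Z=K1_\Omega$, inequality
\eqref{eq:testU} gives $2K\kappa\mu(\Omega)\le kE+kK^2\mu(\Omega)$. Hence
\begin{equation}\label{eq:Omega}
K^2\mu(\Omega)\le k\kappa E .
\end{equation}

\medskip\noindent\emph{Step 2: test functions on the factors.}
Let $y\in Y_i$ be steady, $i\le m$, and let $j\equiv i\pmod m$. Put
\[
D_j(y)=\cD_{0.9K}(p_j^y,p_{j+m}^y),\qquad q_j^y=\tfrac12(p_j^y+p_{j+m}^y),
\]
and let $\zeta$ attain the maximum that defines $D_j(y)$. Comparison with $u\zeta$,
$u\uparrow1$, shows that $\ip{q_j^y}{\zeta^2}\le D_j(y)$. Set $\lambda_j(y)=1$ if
$|\ip{\mu^y}{\zeta}|\le K/20$, and $\lambda_j(y)=1/2$ otherwise. In both cases the
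function $\zeta_j^y=\lambda_j(y)\zeta$ satisfies
$|\zeta_j^y-\ip{\mu^y}{\zeta_j^y}|\le0.95K$ and
\begin{equation}\label{eq:fibre}
\ip{q_j^y}{(\zeta_j^y)^2}\le\lambda_j(y)D_j(y)
\le2\ip{p_{j+m}^y-p_j^y}{\zeta_j^y}-\ip{q_j^y}{(\zeta_j^y)^2}.
\end{equation}

\medskip\noindent\emph{Step 3: stopping.}
By induction on $i=1,\dots,m$ we define the \emph{live} cylinders of $Y_i$, and
functions $z_j,e_j$ on $G$ for $j\equiv i$. A cylinder $y\in Y_i$ is live if it is
steady, if it lies in a live cylinder of $Y_{i-1}$ (when $i>1$), and if on $y$
\begin{equation}\label{eq:stop}
\Big|\sum_{1\le i'<i}z_{i'+lm}\Big|\le\frac K{60},\qquad
\Big|\sum_{1\le i'<i}e_{i'+lm}\Big|\le\kappa K\qquad\text{for all }l\in\Z/k.
\end{equation}
For $x$ in a live cylinder $y\in Y_i$ and $j\equiv i$ put
\[
z_j(x)=\zeta_j^y(x_i)-\ip{\mu^y}{\zeta_j^y},\qquad
e_j(x)=\Big(\frac{\mu(y)}{p_j(y)}-1\Big)\big(z_{j-m}(x)-z_j(x)\big).
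\]
On the other cylinders of $Y_i$ put $z_j=e_j=0$. These functions depend only on
$x_0,\dots,x_i$ and have $\mu$-mean zero on every cylinder of $Y_i$. So they are
martingale differences for $\mu$, and those with different $i$ are orthogonal. By
\eqref{eq:steady}, $|e_j|\le2\kappa(|z_{j-m}|+|z_j|)\le4\kappa K$.

Let $\sum'$ denote summation over all $i\le m$, $j\equiv i$ and live $y\in Y_i$,
and put
\[
Q={\sum}'\mu(y)\ip{\mu^y}{(\zeta_j^y)^2}\ \ge\ \sum_j\|z_j\|_\mu^2 .
\]
Define $Z_j=z_{j-m+1}+\dots+z_j$. This sum has one term for each $i$, so
\begin{equation}\label{eq:Z}
\frac1m\sum_j\|Z_j\|_\mu^2\le Q .
\end{equation}
Moreover $|Z_j|\le K$. Indeed, let $i$ be the last index for which $x$ lies in a
live cylinder of $Y_i$; if there is none, then $Z_j(x)=0$. The terms of $Z_j(x)$
belonging to later indices vanish, and the term belonging to $i$ is at most $0.95K$
in absolute value. The remaining terms add up to a signed sum of at most three of
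the partial sums bounded by $K/60$ in \eqref{eq:stop}.

Let $e^*=\max_{1\le j\le km}|e_1+\dots+e_j|$. It is at most
$\sum_l\max_i|\sum_{i'\le i}e_{i'+lm}|$. Hence \eqref{eq:stop} and Doob's $L^2$
inequality give
\begin{equation}\label{eq:estar}
e^*\le5k\kappa K,\qquad\|e^*\|_\mu^2\le C\kappa^2Q .
\end{equation}

\medskip\noindent\emph{Step 4: the energy estimate.}
Put
\[
\Lambda={\sum}'\mu(y)\ip{p_{j+m}^y-p_j^y}{\zeta_j^y},\qquad
\mathcal T={\sum}'\mu(y)\lambda_j(y)D_j(y).
\]
In $\Lambda$ we may replace $\zeta_j^y$ by $z_j$. Shift the index, and use
$z_{j-m}-z_j=Z_{j-1}-Z_j$ and $\ip{\mu}{e_j}=0$. This gives
\[
\Lambda=\sum_j\ip{p_j}{z_{j-m}-z_j+e_j}
=\sum_j\ip{p_{j+1}-p_j}{Z_j}+\sum_j\ip{p_j-\mu}{e_j}.
\]
By summation by parts in $j$, the last sum is at most $2\ip{U}{e^*}$. Apply
\eqref{eq:test} to the $Z_j$ and \eqref{eq:testU} to $e^*/(5k\kappa)$. With
\eqref{eq:Z} and \eqref{eq:estar} we obtain
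\[
2\Lambda\le kE+Q+C\kappa(E+Q).
\]
Let $Q'$ be defined as $Q$, with $q_j^y$ in place of $\mu^y$. By \eqref{eq:steady},
$q_j^y(x_i)\ge(1-\kappa)\mu^y(x_i)$ if the cylinder $(y,x_i)$ is steady. The
cylinders $(y,x_i)$ that are not steady and have $y$ live are disjoint subsets of
$\Omega$. So \eqref{eq:Omega} gives
\[
Q'\ge(1-\kappa)Q-kK^2\mu(\Omega)\ge(1-\kappa)Q-C\kappa E.
\]
By \eqref{eq:fibre}, $Q'\le\mathcal T\le2\Lambda-Q'$. Therefore
$\mathcal T\le kE+C\kappa(E+Q)$ and $Q\le2\mathcal T+C\kappa E$. As $\kappa$ is
small, it follows that
\begin{equation}\label{eq:energy}
\mathcal T\le(1+C\kappa)kE,\qquad Q\le CE .
\end{equation}

\medskip\noindent\emph{Step 5: conclusion.}
Call $y\in Y_i$ \emph{good} if it is live and $\lambda_j(y)=1$ for all $j\equiv i$.
We claim that, for each $i$, the other cylinders of $Y_i$ have total measure at most
$CE/K^2$.

Suppose that $x\notin\Omega$ lies in a cylinder that is not live. Then one of the
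complete sums $\sum_iz_{i+lm}(x)$, $\sum_ie_{i+lm}(x)$ violates the corresponding
bound in \eqref{eq:stop}, because all terms vanish after the first violation. By
orthogonality and Chebyshev's inequality, such points have measure at most
$CQ/K^2$. If $y$ is live and $\lambda_j(y)=1/2$, then
$\ip{\mu^y}{(\zeta_j^y)^2}\ge(K/40)^2$, so these cylinders also have measure at
most $CQ/K^2$. The claim now follows from \eqref{eq:Omega} and \eqref{eq:energy}.

For good $y\in Y_i$, the measures $(p^y_{i+lm})_{l\in\Z/k}$ form a loop for
$(F_l)$. The hypothesis gives
\[
\|\mu^y\|_{(d)}\le2\kappa+\delta+\frac Rk\sum_{j\equiv i}D_j(y).
\]
For the other cylinders we use $\|\mu^y\|_{(d)}\le1$. By Lemma \ref{lem:tensor},
\[
\|p_j\|_{(md)}\le\|\mu\|_{(md)}
\le\frac{R\mathcal T}{km}+(\delta+2\kappa)(1+CK)+\frac{CE}{K^2}.
\]
Together with \eqref{eq:energy} and $RE\le m$, this proves \eqref{eq:goal}.\qed

\begin{proof}[Proof of Corollary \ref{cor:tour}]
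Put $v=\fol_{N,T}(n)\ge n$ and $d=\frac14\log v>1$. Let $(q_l)$ be a loop of
finitely supported probability measures for $(\langle t_l\rangle)$, and let
$u=\av_l\|q_{l+1}-q_l\|_1$. Then $\|q_l-tq_l\|_1\le2ku$ for all $t\in T$. The level
sets of $f=(q_l-1/v)_+$ have fewer than $v$ elements. The co-area formula therefore
gives $\|f\|_1\le n\sum_{t\in T}\|f-tf\|_1\le2k^2nu$. Thus
$\|q_l\|_{(d)}\le2k^2nu+e^{-4}$. By \eqref{eq:l1}, the necklace satisfies
$\sS(d,1/(20k^2n),Cn^2,1/10)$. Theorem \ref{thm:main} with $M=1/(n\sqrt m)$ shows
that the interlacing satisfies $\sS(md,M,Cmn^2,1/4)$ for $n\ge C\sqrt m$.

Let $p$ be uniform on a set $V$ with $\#\partial_SV\le\epsilon\#V$. The measures
$p_j=\frac12(1+\iota_i(t_l))g_jp$, $j=i+lm$, form a loop, with
$\|p_j-g_jp\|_1\le b\epsilon$ and $\|p_{j+1}-p_j\|_1\le4b\epsilon$. By
\eqref{eq:l1}, $(\#V)^{-1/md}\le Cbn\sqrt m\,\epsilon+1/4$. So $\#V\ge2^{md}$ when
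$1/\epsilon\ge4Cbn\sqrt m$.
\end{proof}

\begin{rem}\label{rem:half}
The constants in \cite[Theorem 1.1]{EZ} can be optimized by the standard minimum
degree argument. If $\#\partial_SV\le\epsilon\#V/r$ with $\epsilon<1$, then at
least $(1-\epsilon)\#V\#T$ pairs $(v,t)\in V\times T$ have $vt\in V$. Delete, one
at a time, points $v$ for which fewer than $(1-\epsilon)\#T/2$ points of $vT$
remain. Each deletion destroys fewer than $(1-\epsilon)\#T$ pairs, so a non-empty
set survives. Thus $1/4$ may be replaced by $(1-\epsilon)/2$. No constant above
$1/2$ works for $T=\{\pm1\}\subset\Z$.
\end{rem}

\subsection{A spectral inequality}

Theorem \ref{thm:main} is useful only while $mM$ is small. Beyond that range we use
its counterpart in $\ell^2$. For a loop $f=(f_l)$ in $\ell^2(N)$ write
\[
\bar f=\av_lf_l,\qquad\|f\|^2=\av_l\|f_l\|_2^2,\qquad
\cE(f)=\av_l\|f_{l+1}-f_l\|_2^2 .
\]
These loops form a Hilbert $N$-module under left translations. Let $\cN(\lambda)$
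be the von Neumann dimension of the spectral subspace of the form $\cE$ for
$[0,\lambda]$.

We use the following standard facts \cite[Chapters 1 and 2]{Luck}. The dimension of
a closed invariant subspace of $\ell^2(N)$ with projection $\Pi$ is
$\tr\Pi=\ip{\Pi\delta_e}{\delta_e}$. If there is a bounded injective equivariant
map from one module to another, the first has dimension at most that of the second.
In particular, a submodule on which $\cE\le\lambda\|\cdot\|^2$ has dimension at
most $\cN(\lambda)$. Restriction to a subgroup of finite index multiplies dimensions
by the index.

For $h,\tau>0$ we say that $\sP(h,\tau)$ holds if
$\cN(\lambda)\le e^{\tau\lambda-h}$ for $0<\lambda\le h/\tau$.

\begin{prop}\label{prop:spec}
If a necklace of length $k$ satisfies $\sP(h,\tau)$, then every $m$-fold
interlacing of it satisfies $\sP(mh',\,m^2\tau+Cm^3h)$, where $h'=h-\log(1+h)$.
\end{prop}

\begin{proof}
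\emph{Step 1: an operator on $\ell^2(N)$.}
For $\phi\in\ell^2(N)$ let $f^\phi$ be the loop that minimizes
$\cE(f)+\|\bar f-\phi\|^2$. It exists, is unique, and depends linearly, boundedly
and equivariantly on $\phi$, because $\cE(f)+\|\bar f\|^2$ is comparable to
$\|f\|^2$. Put $\cQ\phi=\phi-\overline{f^\phi}$ and
$W_l\phi=f^\phi_{l+1}-f^\phi_l$. Minimality means that
\begin{equation}\label{eq:EL}
\ip{\cQ\phi}{\bar g}=\av_l\ip{W_l\phi}{g_{l+1}-g_l}\qquad\text{for every loop }g.
\end{equation}
Taking $g=f^\psi$ gives $\cQ=\cQ^*\cQ+\av_lW_l^*W_l$. So $0\le\cQ\le1$ and
\begin{equation}\label{eq:WW}
\av_lW_l^*W_l=\cQ-\cQ^2 .
\end{equation}

Let $X$ be a random variable whose law is the spectral measure of $\cQ$ at
$\delta_e$. If $\phi$ is in the spectral subspace of $\cQ$ for $[0,\lambda]$, where
$\lambda<1$, then $\|f^\phi\|\ge\|(1-\cQ)\phi\|\ge(1-\lambda)\|\phi\|$, and
\eqref{eq:WW} gives $\cE(f^\phi)\le\frac\lambda{1-\lambda}\|f^\phi\|^2$. With
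$\tau_1=\tau+h$ it follows that
\[
\mathbb P(X\le\lambda)\le\cN\big(\lambda/(1-\lambda)\big)\le e^{\tau_1\lambda-h}
\qquad(0<\lambda\le h/\tau_1).
\]
Hence
\begin{equation}\label{eq:laplace}
\mathbb Ee^{-\tau_1X}=\int_0^\infty\tau_1e^{-\tau_1\lambda}\,
\mathbb P(X\le\lambda)\,d\lambda\le(1+h)e^{-h}=e^{-h'}.
\end{equation}

\emph{Step 2: a factorization.}
Write $|\phi|=\|\cQ^{1/2}\phi\|$. By \eqref{eq:EL}, applied to loops with a single
non-zero entry, the vector $w=(W_{l-1}-W_l-\cQ)\phi$ is orthogonal to all
$F_l$-invariant functions. By \eqref{eq:WW}, $\|w\|\le C|\phi|$ and
$\|\psi-f_l^\psi\|\le C|\psi|$. So
$|\ip w\psi|=|\ip w{\psi-f_l^\psi}|\le C|\phi||\psi|$. Since $\sum_lW_l=0$, we get
$|\ip{W_l\phi}\psi|\le C|\phi||\psi|$. Equivalently,
\begin{equation}\label{eq:factor}
W_l=\cQ^{1/2}\tilde W_l\,\cQ^{1/2}\qquad\text{with }\|\tilde W_l\|\le C.
\end{equation}

\emph{Step 3: the interlacing.}
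We have $\ell^2(G)=\ell^2(X_0)\otimes\ell^2(N)^{\otimes m}$. A superscript $(i)$
means that an operator acts on the $i$-th factor $\ell^2(N)$. The operator
$\Sigma=\sum_i\cQ^{(i)}$ is a right convolution on $G$. Its spectral measure at
$\delta_e$ is the law of a sum of $m$ independent copies of $X$. By
\eqref{eq:laplace},
\begin{equation}\label{eq:chernoff}
\tr1_{[0,\lambda]}(\Sigma)\le e^{\tau_1\lambda-mh'}.
\end{equation}

Let $g$ be a loop in $\ell^2(G)$ for the interlacing. Fix $i$, and write each
$j\in\Z/km$ as $i+lm+b$ with $0\le b<m$. The numbers $c_b=(m-1-2b)/2m$ have sum
zero and satisfy $|c_b|\le1/2$. Since the differences $g_{j+1}-g_j$ sum to zero,
\[
\bar g-\av_lg_{i+lm}=\frac1k\sum_j\frac{m-1-b}m(g_{j+1}-g_j)
=\frac1k\sum_jc_b(g_{j+1}-g_j).
\]
Put $T_{ij}=(W_l+c_b\cQ)^{(i)}$. Apply \eqref{eq:EL} in the $i$-th factor to
$(g_{i+lm})_l$, add the identity above paired with $\cQ^{(i)}\phi$, and sum over
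$i$. For $\phi\in\ell^2(G)$ we get
\[
\ip{\Sigma\phi}{\bar g}=m\av_j\Big\langle\sum_iT_{ij}\phi,\ g_{j+1}-g_j\Big\rangle .
\]
By \eqref{eq:WW} and $\sum c_b=0$ we have $\av_jT_{ij}^*T_{ij}\le\cQ^{(i)}$.
Operators acting on different factors commute, so \eqref{eq:factor} gives
\[
|\ip{T_{ij}\phi}{T_{i'j}\phi}|\le C\ip{\cQ^{(i)}\cQ^{(i')}\phi}{\phi}
\qquad(i\ne i').
\]
By the Cauchy--Schwarz inequality,
\[
\ip{\Sigma\phi}{\bar g}^2\le m^2\cE(g)\big(\ip{\Sigma\phi}\phi+C\|\Sigma\phi\|^2\big).
\]

Suppose that $1_{[0,\lambda]}(\Sigma)\bar g=0$. Taking $\phi=\Sigma^{-1}\bar g$
gives $\|\bar g\|^2\le m^2(\lambda^{-1}+C)\cE(g)$. Also
$\|g\|^2\le\|\bar g\|^2+k^2m^2\cE(g)$. So there is $C_1=C_1(k)$ such that the map
$g\mapsto1_{[0,\lambda]}(\Sigma)\bar g$ is injective on the spectral subspace of
$\cE$ for $[0,\lambda']$, where $1/\lambda'=m^2(\lambda^{-1}+C_1)$. The dimension of
that subspace is therefore bounded by \eqref{eq:chernoff}. Finally, put
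$\tilde\tau=m^2\tau_1+C_1m^3h'$. For $0<\lambda'\le mh'/\tilde\tau$ we have
\[
\tau_1\lambda=\frac{m^2\tau_1\lambda'}{1-C_1m^2\lambda'}\le\tilde\tau\lambda' .
\]
This proves $\sP(mh',\tilde\tau)$, and $\tilde\tau\le m^2\tau+Cm^3h$.
\end{proof}

\section{Product subgroups in Grigorchuk groups}\label{sec:groups}

From now on $c$ and $C$ denote positive absolute constants.

We recall the definition from \cite{Gri}. Automorphisms of the binary tree act on
the right. The involution $a$ changes the first letter of a word, and $(g_0,g_1)$
is the automorphism that fixes the first level and has sections $g_0,g_1$. Let
$A=\langle a\rangle$ and $B=(\Z/2)^2$. Identify the three letters with the three
epimorphisms $B\to A$, and let $\sigma$ be the shift on sequences. For
$\beta\in B$ put
\[
\beta_\omega=(\omega_1(\beta),\beta_{\sigma\omega}).
\]
The group $G_\omega$ is generated by $a$ and the $\beta_\omega$. As $\omega$ is not
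eventually constant, $B$ embeds in $G_\omega$. We drop the subscript and take
$S=(A\cup B)\setminus\{1\}$. The group $G_\omega$ is infinite.

We need the well-known fact that the retraction $A*B\to B$ factors through
$G_\omega$. To see this, take a non-empty reduced word that is trivial in
$G_\omega$. It has length at least $2$ and fixes the first level. Its two section
words are shorter and are trivial in $G_{\sigma\omega}$, and the product of their
images in $B$ is the image of the original word. Now use induction on the length,
for all $\omega$ at once.

Suppose that $\omega_1=\dots=\omega_L$, and put $m=2^L$, $G=G_\omega$,
$G'=G_{\sigma^L\omega}$. Let $t$ generate $\ker\omega_1$, let
$s\in B\setminus\{1,t\}$, and define elements of $G$ by
\[
r=as,\qquad t_j=r^jtr^{-j}.
\]
A prime denotes the corresponding element of $G'$. If $\omega_{L+1}\ne\omega_L$ we
call the block \emph{complete}, and in that case we choose
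$s\in\ker\omega_{L+1}$.

\begin{lem}\label{lem:structure}
\begin{enumerate}
\item[(i)] The elements $t_1,\dots,t_m$ generate a copy of $(\Z/2)^m$, all of whose
elements have length at most $5m$.
\item[(ii)] Suppose that the block is complete. Then $D=\langle a,s'\rangle$ has
order $8$, $r^{4m}=1$, and $G'=N\rtimes D$, where
$N=\langle t_0',\dots,t_3'\rangle$. The necklace
$(\langle t_j\rangle)_{j\in\Z/4m}$ in $G$ is an $m$-fold interlacing of the
necklace $(\langle t'_l\rangle)_{l\in\Z/4}$ in $N$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $(as_\omega)^2=(s_{\sigma\omega}a,\,as_{\sigma\omega})$. By induction, for
$b\le L$ the element $r^{2^b}$ fixes level $b$ and has sections
$(as_{\sigma^b\omega})^{\pm1}$ there, with exponent $+1$ at the vertex $1^b$. So
$r^m$ fixes level $L$, while $r^{m/2}$ fixes no vertex of that level. Thus $r$ acts
on level $L$ as an $m$-cycle.

Let $\iota(g)$ act as $g$ below $1^L$ and trivially elsewhere, and put
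$\iota_i(g)=r^i\iota(g)r^{-i}$. For $1\le i\le m$ these embeddings act on disjoint
subtrees. Since $t=\iota(t')$ and $r^m\iota(g)r^{-m}=\iota(r'gr'^{-1})$, we have
\[
t_{i+lm}=\iota_i(t'_l).
\]
Together with the identity
$t_1^{\epsilon_1}\cdots t_m^{\epsilon_m}
=rt^{\epsilon_1}\cdots rt^{\epsilon_m}r^{-m}$, this proves (i).

In (ii) we have $s'=(1,s'')$ and $t'=(a,t'')$, where double primes refer to
$G''=G_{\sigma^{L+1}\omega}$. So $r'^2=(s'',s'')$ has order $2$. Hence $\#D=8$ and
$r^{4m}=1$, and the statement on necklaces follows. The group $N$ contains $t'$ and
is normalized by $r'$ and $s'$, so it is normal and $G'=ND$. The retraction onto
$B$ provides a homomorphism $G''\to\Z/2$ that kills $a$ and $t''$ but not $s''$.
Applying it to the two sections gives a homomorphism
$G'\to(\Z/2)^2\rtimes A$ that kills $N$ and maps $D$ onto this group of order $8$.
Hence $N\cap D=\{1\}$.
\end{proof}

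We pass from loops to $B$-invariant functions as follows. Suppose that $f_j$ is
$t_j$-invariant, where $j$ runs modulo the order of $r$, or over $\Z$ with finitely
many $f_j$ non-zero. Put
\begin{equation}\label{eq:Phi}
\Phi(f)=\sum_j(r^{-j}f_j+sr^{-j}f_j).
\end{equation}
This function is $B$-invariant. Since $a=sr^{-1}$ and $as=r$,
\begin{equation}\label{eq:aPhi}
a\Phi(f)=\sum_j(r^{-j}f_{j+1}+sr^{-j}f_{j-1}).
\end{equation}
The same formulas hold in $G'$, with $r',s',t'_l$.

We say that $G_\omega$ satisfies $\sS(d,M,R,\delta)$ if
$\|p\|_{(d)}\le R\,\cD_M(p,ap)+\delta$ for all finitely supported $B$-invariant
probability measures $p$. We define $\cN_{G_\omega}(\lambda)$ and the property
$\sP(h,\tau)$ for $G_\omega$ by means of the form $\|f-af\|^2$ on the $B$-invariant
functions in $\ell^2(G_\omega)$.

\begin{lem}\label{lem:step}
Suppose that the block is complete.
\begin{enumerate}
\item[(i)] If $G'$ satisfies $\sS(d,\,0.9\,mM,\,R,\,\delta)$, then $G$ satisfies
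\[
\sS\big(md,\ M,\ mR+CM^{-2},\ \delta+3/d+C\sqrt{mM}\big).
\]
\item[(ii)] If $G'$ satisfies $\sP(h,\tau)$ with $h\ge4$, then $G$ satisfies
\[
\sP\big(m(h-\log(8+8h)),\ m^2\tau+Cm^3h\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $f$ be a loop on $N$ for $(\langle t'_l\rangle)$, extended by zero to $G'$. The
eight terms of $\Phi(f)$ are supported on distinct cosets of $N$. If the $f_l$ are
probability measures, then so is $p=\Phi(f)/8$. By \eqref{eq:aPhi} and convexity,
\[
\cD_{M'}(p,ap)=\av_l\cD_{M'}(f_l,f_{l+1})\ \text{ for all }M',\qquad
\|p\|_{(d)}\ge8^{-1/d}\av_l\|f_l\|_{(d)} .
\]
So in case (i) the necklace in $N$ satisfies $\sS(d,0.9\,mM,R,\delta+3/d)$.
Likewise $\|\Phi(f)\|^2=8\|f\|^2$ and $\|\Phi(f)-a\Phi(f)\|^2=8\cE(f)$. As
$[G':N]=8$, this necklace has $\cN\le8\cN_{G'}$. So in case (ii) it satisfies
$\sP(h-\log8,\tau)$.

Theorem \ref{thm:main} and Proposition \ref{prop:spec} now give the asserted
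properties for the necklace $(\langle t_j\rangle)$ in $G$. If $f$ is a
$B$-invariant function on $G$, then $(r^jf)_j$ is a loop for this necklace, and
each pair of consecutive terms is a translate of $(f,rf)=(f,af)$. Hence both
properties pass to $G$.
\end{proof}

\section{Lower bounds on F{\o}lner functions}\label{sec:lower}

Fix $\omega$ and $j$, and let $L_1,\dots,L_\nu$ be the lengths of the blocks of
$\omega_1\dots\omega_j$. All blocks except possibly the last are complete. Put
\[
m_i=2^{L_i},\qquad k_i=L_1+\dots+L_{i-1},\qquad G_i=G_{\sigma^{k_i}\omega}.
\]
Let $H$ be a large absolute constant, and define
\[
R_\nu=m_\nu^2,\quad R_i=m_iR_{i+1}+m_i^2,\qquad
w_\nu=H+m_\nu/4,\quad w_i=m_iw_{i+1},\qquad d_i=w_i/16 .
\]
Then $R_1=R_\omega(j)$, $\ 2^{k_i}R_i\le R_1$, and $w_1\ge2^j/4$.

We start in $G_\nu$ with the averaging argument of \cite{CSC}. By Lemma
\ref{lem:structure}(i), a ball of integer radius $\rho\ge5m_\nu$ in $G_\nu$ has
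$v\ge\max(2^{m_\nu},\rho)\ge2^{m_\nu/2}\sqrt\rho$ elements. Choose
$\rho\le Cm_\nu$ so that $v\ge4e^{w_\nu}$. Let $\Theta$ be the average of the
translations by the elements of this ball. For $B$-invariant $f$ we have, in
$\ell^1$ and in $\ell^2$,
\begin{equation}\label{eq:Theta}
\|f-\Theta f\|\le\rho\|f-af\| .
\end{equation}

\begin{lem}\label{lem:l2}
For each $i$ we have $\cN_{G_i}(c/R_i)\le e^{-w_i/4}$. Moreover $G_i$ satisfies
$\sS(d_i,M,CR_i/M,1/25)$ for all $M\le1$.
\end{lem}

\begin{proof}
By \eqref{eq:Theta}, $\|\Theta f\|\ge\|f\|/2$ on the spectral subspace of $G_\nu$
for $[0,1/(4\rho^2)]$. The dimension of this subspace is therefore at most
$4\tr\Theta^*\Theta=4/v\le e^{-w_\nu}$. So $G_\nu$ satisfies
$\sP(h_\nu,\tau_\nu)$ with $h_\nu=w_\nu$ and $\tau_\nu=4\rho^2w_\nu$. Repeated use
of Lemma \ref{lem:step}(ii) gives $\sP(h_i,\tau_i)$ for $G_i$, where $h_i\le w_i$
and
\[
\frac{h_i}{w_i}\ge\frac{h_{i+1}}{w_{i+1}}-\frac{\log(8+8w_{i+1})}{w_{i+1}},\qquad
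\frac{\tau_i}{w_i}\le m_i\frac{\tau_{i+1}}{w_{i+1}}+Cm_i^2 .
\]
Since $w_i\ge2^{\nu-i}H$ and $H$ is large, $h_i\ge w_i/2$ at every step. Also
$\tau_i\le Cw_iR_i$. Taking $\lambda=h_i/(2\tau_i)$ gives the first statement.

Let $\Pi$ be the spectral projection of $G_i$ for $[0,c/R_i]$, and let $f=\sqrt p$,
where $p$ is a $B$-invariant probability measure. Then
$|\Pi f(x)|^2\le\|\Pi\delta_x\|^2=\tr\Pi\le e^{-4d_i}$. Since
$p\le2(f-\Pi f)^2+2(\Pi f)^2$,
\[
\|p\|_{(d_i)}\le2\|f-\Pi f\|_2^2+2e^{-4}\le CR_i\|f-af\|_2^2+1/25 .
\]
Now use \eqref{eq:l2}.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:grig}]
Put $M_1=R_1^{-1/2}$ and $M_{i+1}=0.9\,m_iM_i$. Let $K_0$ be a small absolute
constant. Let $u$ be the first index less than $\nu$ with $m_uM_u>K_0$, and put
$u=\nu$ if there is none. We claim that
\begin{equation}\label{eq:start}
G_u\text{ satisfies }\sS\big(d_u,\ M_u,\ C(R_u+M_u^{-2}),\ 1/10\big).
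\end{equation}
Since $\cD_M$ is monotone, it suffices to prove this with some $M\le M_u$ as the
second parameter.

If $u<\nu$, take $M=K_0/m_u$. Lemma \ref{lem:l2} gives
$\sS(d_{u+1},0.9K_0,CR_{u+1}/K_0,1/25)$ for $G_{u+1}$. By Lemma \ref{lem:step}(i),
$G_u$ satisfies $\sS(d_u,M,CR_u/K_0^2,\delta)$ with
$\delta=1/25+3/d_{u+1}+C\sqrt{K_0}\le1/10$.

If $u=\nu$, take $M=\min(M_\nu,1/(20\rho))$. We have $\|\Theta p\|_\infty\le1/v$.
So \eqref{eq:Theta} and \eqref{eq:l1} give
\[
\|p\|_{(d_\nu)}\le\rho\|p-ap\|_1+v^{-1/d_\nu}
\le\frac\rho{2M}\cD_M(p,ap)+\frac1{40}+e^{-16},
\]
and $\rho/M\le C(m_\nu^2+M_\nu^{-2})$. This proves \eqref{eq:start}.

Now apply Lemma \ref{lem:step}(i) for $i=u-1,\dots,1$. We find that $G_\omega$
satisfies $\sS(d_1,M_1,R,\delta)$ with
\[
R\le C2^{k_u}R_u+C\sum_{i\le u}2^{k_i}M_i^{-2},\qquad
\delta\le\frac1{10}+\sum_i\frac3{d_i}+C\sum_{i<u}\sqrt{m_iM_i}.
\]
The ratio of consecutive terms $2^{k_i}M_i^{-2}$ is $1/(0.81m_i)\le1/1.62$, so
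$R\le CR_1$. The numbers $m_iM_i$ grow by a factor of at least $1.8$ at each step,
and are at most $K_0$ for $i<u$. The constant in the bound for $\delta$ is that of
Lemma \ref{lem:step}, which does not depend on $H$ or $K_0$. So $\delta\le1/4$ for
suitable $H$ and $K_0$. By \eqref{eq:l1}, every finitely supported $B$-invariant
probability measure satisfies
\[
\|p\|_{(d_1)}\le C\sqrt{R_1}\,\|p-ap\|_1+1/4 .
\]

Let $\#\partial_SV\le\epsilon\#V$, and let $p$ be the average over $B$ of the
uniform measure on $V$. It is within $2\epsilon$ of that measure in $\ell^1$, and
$\|p-ap\|_1\le6\epsilon$. Hence $(\#V)^{-1/d_1}\le C\sqrt{R_1}\,\epsilon+1/4$. If
$1/\epsilon\ge4C\sqrt{R_1}$, then $\#V\ge2^{d_1}$, and $d_1\ge2^j/64$.
\end{proof}

\section{Construction of F{\o}lner sets}\label{sec:upper}

By a \emph{test function} on a Grigorchuk group we mean a finitely supported,
non-negative, $B$-invariant function $f$ with $\|f\|_2=1$. Let
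$\vartheta(f)\in(0,\pi/2]$ be the angle between $f$ and $af$. We return to the
notation of Lemma \ref{lem:structure}.

\begin{lem}\label{lem:upper}
\begin{enumerate}
\item[(i)] There is a test function $f$ on $G$ with $\vartheta(f)\le\pi/m$ and
$\#\supp f\le4^m$.
\item[(ii)] If the block is complete and $f'$ is a test function on $G'$, then
there is a test function $f$ on $G$ with
\[
\vartheta(f)^{-2}\ge m\,\vartheta(f')^{-2}+cm^2,\qquad
\#\supp f\le(16\,\#\supp f')^m .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Given $t_j$-invariant functions $f_j\ge0$ on $G$, let $f$ be the normalized square
root of $\Phi((f_j^2)_j)$. By \eqref{eq:Phi}, \eqref{eq:aPhi} and the
Cauchy--Schwarz inequality,
\begin{equation}\label{eq:angle}
\cos\vartheta(f)\ge\frac{\sum_j\ip{f_j}{f_{j+1}}}{\sum_j\|f_j\|^2},\qquad
\#\supp f\le2\sum_j\#\supp f_j .
\end{equation}
For (i), let $F=\langle t_1,\dots,t_m\rangle$. Take $f_j=\sin(\pi j/(m+1))1_F$ for
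$1\le j\le m$, and $f_j=0$ for all other $j\in\Z$. The quotient in
\eqref{eq:angle} equals $\cos(\pi/(m+1))$, and $2m2^m\le4^m$.

For (ii) put $\vartheta=\vartheta(f')$ and $\eta=\sqrt m\,\vartheta$. If
$\eta\ge2\pi$, then $m\vartheta^{-2}\le m^2/(4\pi^2)$ and the function from (i)
suffices. Assume that $\eta\le2\pi$.

The unit vectors $r'^lf'$, $l\in\Z/4$, are $t'_l$-invariant, and consecutive ones
make the angle $\vartheta$. Join them by geodesic arcs. This gives a closed curve
$\xi(u)$, $u\in\R/4\Z$, of speed $\vartheta$ in the unit sphere of $\ell^2(G')$,
with $\xi(l)=r'^lf'$. Put
\[
g(u)=\bigotimes_{i=1}^m\xi(u-i/m)\in\ell^2(G'^m).
\]
For $I\subset\{1,\dots,m\}$, let $g^I$ be obtained from $g$ by replacing $\xi$ with
the unit tangent $\dot\xi/\vartheta$ in the factors indexed by $I$. For
$u\notin\frac1m\Z$ the vectors $g^I$ are orthonormal, and
\[
\frac{d}{du}g^I=\vartheta\sum_{i\notin I}g^{I\cup\{i\}}
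-\vartheta\sum_{i\in I}g^{I\setminus\{i\}} .
\]
In particular $\|\dot g\|=\eta$. We shorten this curve by moving it in the
direction
\[
v=\frac1m\sum_{i<i'}\psi_i\psi_{i'}\,g^{\{i,i'\}},\qquad
\psi_i(u)=\sin^2\big(\pi(u-i/m)\big).
\]
The function $\psi_i$ vanishes at the corners of the $i$-th factor. So $v$ is
continuous and piecewise smooth, and at $u=l+i/m$ both $g$ and $v$ are invariant
under $t'_l$ acting in the $i$-th factor.

The coefficient of $g^I$ in $\dot v$ is $O(\vartheta)$, $O(1/m)$ or
$O(\vartheta/m)$ according as $\#I=1$, $2$ or $3$, and it vanishes otherwise. Since
$\eta\le2\pi$, we get $\|\dot v\|^2\le C_0$ for an absolute constant $C_0$. The
mean of $\psi_i\psi_{i'}$ over $u$ is at least $1/8$. So the mean of
\[
\ip{\dot g}{\dot v}=-\frac{2\vartheta^2}m\sum_{i<i'}\psi_i\psi_{i'}
\]
is at most $-\eta^2/16$. With $\epsilon=\eta^2/(16C_0)$, the mean of
$\|\dot g+\epsilon\dot v\|^2$ is therefore at most $\eta^2(1-c\eta^2)$.

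Let $\gamma=(g+\epsilon v)/\|g+\epsilon v\|$. As $v\perp g$, the denominator is at
least $1$, so this normalization does not increase the speed. Shifting $u$ by $1/m$
acts on $\gamma$ by a fixed isometry, which permutes the factors cyclically and
applies $r'$ to one of them. Hence the angle $\alpha$ between $\gamma(j/m)$ and
$\gamma((j+1)/m)$ does not depend on $j$, and
$m^2\alpha^2\le\eta^2(1-c\eta^2)$.

Finally, identify $N^m$ with $\prod\iota_i(N)\le G$, and put
\[
f_j(x)=\Big(\sum_{y\in D^m}\gamma(j/m)(yx)^2\Big)^{1/2},\qquad x\in N^m,\ j\in\Z/4m.
\]
The $f_j$ are $t_j$-invariant unit vectors, $\ip{f_j}{f_{j+1}}\ge\cos\alpha$, and
$\#\supp f_j\le(4\,\#\supp f')^m$. By \eqref{eq:angle} we obtain a test function
with $\vartheta(f)\le\alpha$, so that
\[
\vartheta(f)^{-2}\ge m^2(\eta^{-2}+c)=m\vartheta^{-2}+cm^2 .
\]
The bound on the support follows from $8m\le4^m$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:grig}]
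Apply Lemma \ref{lem:upper}(i) to the last block of $\omega_1\dots\omega_j$, and
then part (ii) to the earlier blocks in turn. We obtain a test function $f$ on
$G_\omega$ with
\begin{equation}\label{eq:testfn}
\vartheta(f)^{-2}\ge cR_\omega(j),\qquad
\log\#\supp f\le\log16\sum_i2^{k_i}m_i\le C2^j .
\end{equation}
Since $\|f^2-af^2\|_1\le2\vartheta(f)$, the co-area formula gives a non-empty level
set $V$ of $f^2$ with $\#(V\triangle Va)\le2\vartheta(f)\#V$. This set is
$B$-invariant, so $\#\partial_SV\le\vartheta(f)\#V$. This proves the upper bound.

The function $R_\omega$ is increasing, and its definition gives
\begin{equation}\label{eq:R}
R_\omega(1)=4,\qquad R_\omega(j)\ge2^{j+1},\qquad R_\omega(j+1)\le4R_\omega(j).
\end{equation}
So $n^2\le R_\omega(J(n))\le4n^2$ and $J(4n)\ge J(n)+1$ for $n\ge1$. Constants in
the exponent can thus be absorbed in the argument, and
$\fol_{G_\omega}(n)\simeq\exp(2^{J(n)})$. For the first Grigorchuk group all blocks
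have length one, and $R_\omega(j)=4(2^j-1)$.
\end{proof}

\section{Corollaries on oscillation and return probability}

\begin{proof}[Proof of Corollary \ref{cor:osc}]
(i) The upper bound follows from $R_\omega(j)\ge2^j$. If all blocks have length at
most $L$, then $R_\omega(j)\le2^{j+L+1}$, which gives the equivalence. Conversely,
a constant block of length $L$ ending at position $j$ gives
$R_\omega(j)\ge2^{j+L}$. Then $\fol_{G_\omega,S}(n)\le\exp(C2^{-L}n^2)$ at
$n=c2^{(j+L)/2}$, so the equivalence fails if $L$ is unbounded.

(ii) By \eqref{eq:R}, $R_\omega(j)\le4^j$. Take $k\ge2$ with
$\omega_k\ne\omega_{k+1}$, and put $j=\lfloor3k/2\rfloor$. Then
\[
R_\omega(j)=R_\omega(k)+2^kR_{\sigma^k\omega}(j-k)\le2\cdot4^k ,
\]
so $\fol_{G_\omega,S}(C2^k)\ge\exp(c2^{3k/2})$. Now suppose that the maximal blocks
of $\omega$ end at positions $k_i$ with $k_{i+1}/k_i\to\infty$. For
$k_i<j\le k_{i+1}$,
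\[
\log_2R_\omega(j)\ge\max(2k_i-k_{i-1},\,2j-k_i)\ge(4j-k_{i-1})/3=(4/3-o(1))j .
\]
Hence $\log\fol_{G_\omega,S}(n)\le n^{3/2+o(1)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:return}]
By \cite{PSC}, a change of $\mu$ alters $\mu^{(2n)}(e)$ only by constant factors in
its value and in $n$. As $I(2n)\le I(n)+1$, we may take $\mu=u_B*u_A*u_B$, where
$u_A$ and $u_B$ are uniform on $A$ and $B$. Its Markov operator $P$ is positive and
vanishes on the orthogonal complement of the $B$-invariant functions. For
$B$-invariant $f$ we have $\ip{(1-P)f}f=\|f-af\|^2/4$. Lemma \ref{lem:l2} gives,
for every $j$,
\[
\mu^{(2n)}(e)=\tr P^{2n}\le\exp(-c2^j)+\exp(-cn/R_\omega(j)).
\]
For the test function in \eqref{eq:testfn},
\[
\mu^{(2n)}(e)\,\#\supp f\ge\ip{P^{2n}f}f\ge\ip{Pf}f^{2n}\ge\exp(-Cn/R_\omega(j)).
\]
Take $j=I(n)$. By \eqref{eq:R} we have $n\le2^jR_\omega(j)\le8n$, and both bounds
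follow.
\end{proof}

\end{document}
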